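\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\usepackage{titlesec}
\usepackage[all]{xy}

\titleformat{\section}[block]{\large\scshape\centering}{\thesection.}{1em}{}
\titleformat{\subsection}[block]{\scshape\centering}{\thesubsection.}{1em}{}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{corollary*}{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\CC{\mathbb C}
\newcommand\QQ{\mathbb Q}
\newcommand\ZZ{\mathbb Z}
\newcommand\OO{\mathcal O}
\newcommand\FF{\mathcal F}
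\newcommand\GG{\mathcal G}
\newcommand\MM{\mathcal M}
\newcommand\WW{\mathcal W}
\newcommand\mm{\mathfrak m}
\newcommand\Hd{\mathsf H}
\newcommand\ca{\mathrm{ca}}
\newcommand\Jabs{J^{\mathrm{abs}}}
\newcommand\MCM{\mathrm{MCM}}
\newcommand\sMCM{\underline{\mathrm{MCM}}}
\newcommand\DB{\underline{\Omega}}
\newcommand\loc{\langle t\rangle}
\DeclareMathOperator{\sEnd}{\underline{End}}
\DeclareMathOperator{\sHom}{\underline{Hom}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\dtr}{dtr}
\DeclareMathOperator{\At}{At}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\id}{id}
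\DeclareMathOperator*{\holim}{holim}

\title{\scshape The Cohomology Annihilator of an\\ Isolated Hypersurface Singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We describe the cohomology annihilator of an isolated complex hypersurface singularity of any dimension. The role which the conductor plays for curves is taken by the middle step of the $V$-filtration on the Milnor algebra. There are two corrections. One comes from derivations of the coefficient field and vanishes for equations with algebraic coefficients. The other comes from algebraic cycles and vanishes if the centre of the spectrum is not a spectral number. We deduce a Milnor--Jung formula in every dimension, and we extend Buchweitz's observation that the cohomology annihilator has half the colength of the Jacobian ideal. For the cone over a smooth projective hypersurface of even dimension, the cohomology annihilator detects the number of independent algebraic cycles. The main step uses algebraic $K$-theory to realize Du Bois cohomology classes as traces of endomorphisms of maximal Cohen--Macaulay modules.
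\end{abstract}

\section{Introduction}

The cohomology annihilator $\ca(R)$ of a commutative Noetherian ring $R$, introduced by Iyengar and Takahashi \cite{IT}, consists of the elements which kill all Ext groups between finitely generated modules from some fixed degree on. For the rings of algebraic geometry its radical defines the singular locus \cite{IT,Liu,Kim}. The ideal itself is much harder to find, because its definition involves all modules at once.

Building on a result of Wang \cite{Wang}, Esentepe \cite{E} proved that the cohomology annihilator of a reduced complete Gorenstein curve singularity is its conductor, and he transferred this computation to double branched covers of plane curves. His theorem explains an observation of Buchweitz: for certain plane curves, the colength of $\ca(R)$ is half that of the Jacobian ideal $J_R$. Later work treats further rings of dimension one \cite{E2} and gives containments in higher dimension \cite{Liu,ET}. Apart from double branched covers of curves and a few special rings, no formula in higher dimension seems to have been known, even for $x^3+y^4+z^5$. In this paper we give one for all isolated hypersurface singularities over $\CC$.

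The answer has three ingredients, which we set up in Section 2. Let $R=\CC[\![x_1,\ldots,x_n]\!]/(f)$. The $V$-filtration on the Milnor algebra, whose jumps are the spectral numbers of $f$, gives a decreasing family of ideals $V_R^\alpha\supseteq J_R$. The \textit{absolute Jacobian ideal} $\Jabs_R$ is obtained by differentiating the coefficients of $f$ as well as its variables; it equals $J_R$ if the coefficients are algebraic numbers. Finally, $\rho(f)$ is the rank of the Euler form on matrix factorizations of $f$ if $n$ is even, and of $f+z^2$ if $n$ is odd.

\begin{theorem*}[\ref{maintheorem}]
Let $R=\CC[\![x_1,\ldots,x_n]\!]/(f)$ be an isolated singularity. Then
\[
V_R^{>n/2}+\Jabs_R\ \subseteq\ \ca(R)\ \subseteq\ V_R^{n/2}+\Jabs_R ,
\]
and the second inclusion has colength $\rho(f)$. If $n\geq4$ is even, then
\[
\ca(R)=\{\,r\in V_R^{n/2}+\Jabs_R \;:\; \langle r,\ch M\rangle=0\text{ for all }M\in\MCM(R)\,\}.
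\]
\end{theorem*}

Here $\ch M$ is the Chern character of a maximal Cohen--Macaulay module and $\langle-,-\rangle$ is the residue pairing. Adding squares of new variables to $f$ does not change $R/\ca(R)$, so the last formula covers every $n$. If $n/2$ is not a spectral number, the two bounds agree and no modules appear in the answer.

Section 3 contains examples. Two of them show behaviour which does not occur for curves. The cone over a smooth quintic threefold has $\dim_\CC R/\ca(R)=512$ if its coefficients are algebraic, and $121$ if they are algebraically independent. For the cone over a smooth quartic surface, $\dim_\CC R/\ca(R)$ is $30$ plus the Picard number of the surface.

The proof goes through a slightly larger ideal $\ca^+(R)$, the common annihilator of the Jacobson radicals of all stable endomorphism rings. In Section 4 we express it as the annihilator of certain traces in the Hodge cohomology of the punctured spectrum. In Section 5 we determine, for an arbitrary isolated singularity, which classes are traces. This requires the existence of enough modules, and we obtain them from the descent theorem for infinitesimal $K$-theory of Corti\~nas, Haesemeyer, Schlichting and Weibel \cite{CHSW}. In Section 6 we convert the answer into a Hodge ideal in the sense of Musta\c{t}\u{a} and Popa \cite{MP}, and then deduce the main theorem.

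\begin{theorem*}[\ref{radicaltheorem}]
Suppose that $n=2q+2\geq4$, and let $I_q(f)$ be the $q$th Hodge ideal of $f$. Then
\[
\ca^+(R)=I_q(f)R+\Jabs_R=V_R^{n/2}+\Jabs_R .
\]
\end{theorem*}

In Section 7 we return to the question which motivated \cite{E}. We prove a Milnor--Jung formula in all dimensions, with the following special case.

\begin{corollary*}[\ref{buchweitz}]
If $f$ is weighted homogeneous with algebraic coefficients and $n/2$ is not a spectral number, then
\[
\dim_\CC \frac{R}{J_R}=2\dim_\CC\frac{R}{\ca(R)} .
\]
\end{corollary*}

We also identify $\rho(f)$ for cones of odd dimension. The result shows that replacing $\rho(f)$ in the main theorem by the number of independent primitive Hodge classes would amount to proving the Hodge conjecture for smooth projective hypersurfaces.

\section{Background and Preliminaries}

Throughout, $n\geq2$, $S=\CC[\![x_1,\ldots,x_n]\!]$, and $f\in(x_1,\ldots,x_n)^2$ has an isolated critical point at the origin. We take $f$ to be a polynomial, which is no loss by finite determinacy. We put
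\[
R=S/(f),\qquad S_0=\CC[x_1,\ldots,x_n]_{(x_1,\ldots,x_n)},\qquad R_0=S_0/(f),\qquad Q_f=S/(\partial_1f,\ldots,\partial_nf).
\]
The Milnor number is $\mu=\dim_\CC Q_f$. The maximal ideal of the local ring under discussion is denoted by $\mm$.

\subsection{Cohomology Annihilators.}
For a Gorenstein local ring $A$, we write $\MCM(A)$ for the category of finitely generated maximal Cohen--Macaulay modules and $\sMCM(A)$ for its stable category \cite{B}. By \cite[Lemma 2.3]{E},
\[
\ca(A)=\bigcap_{M\in\MCM(A)}\ann_A\sEnd_A(M).
\]
For $A=R$ or $R_0$, the rings $\sEnd_A(M)$ are finite dimensional $\CC$-algebras.

\begin{definition}
For $A=R$ or $R_0$, we put
\[
\ca^+(A)=\bigcap_{M\in\MCM(A)}\ann_A\rad\sEnd_A(M).
\]
\end{definition}

Since $\mm\cdot\id_M$ lies in the radical, we have
\begin{equation}\label{sandwich}
\mm\cdot\ca^+(A)\subseteq\ca(A)\subseteq\ca^+(A).
\end{equation}

A matrix factorization of $f$ is a $\ZZ/2$-graded free $S$-module of finite rank with an odd endomorphism $\delta$ such that $\delta^2=f$. Their homotopy category is equivalent to $\sMCM(R)$ \cite{Eis}. Thus $r\in S$ maps into $\ca(R)$ if and only if, for every matrix factorization, there is an odd $h$ with $r=\delta h+h\delta$.

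A derivation $D$ of the field $\CC$ acts on power series through their coefficients. We write $f^D$ for the image of $f$ under this derivation of $S$.

\begin{definition}
The Jacobian ideal $J_R$ is generated by $\partial_1f,\ldots,\partial_nf$. The absolute Jacobian ideal $\Jabs_R$ is generated by $J_R$ and the elements $f^D$ for $D\in\mathrm{Der}_\QQ(\CC)$. The ideals of $R_0$ with the same generators are denoted by $J$ and $\Jabs$.
\end{definition}

Applying a derivation to $\delta^2=f$ gives a homotopy, so $\Jabs_R\subseteq\ca(R)$. If $f$ has algebraic coefficients, then $f^D=0$ for every $D$ and $\Jabs_R=J_R$.

\begin{lemma}\label{completion}
We have $\ca^+(R)=\ca^+(R_0)R$.
\end{lemma}

\begin{proof}
The stable endomorphism ring of an object of $\MCM(R_0)$ has finite length, so completion does not change it. Every object of $\sMCM(R)$ is a direct summand of such a completion \cite[Proposition A.1]{KMV}, and $\rad(e\Lambda e)=e(\rad\Lambda)e$ for an idempotent $e$ of a ring $\Lambda$. Hence $\ca^+(R)\cap R_0=\ca^+(R_0)$. This suffices, since $\ca^+(R)$ contains $J_R$ and therefore a power of $\mm$.
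\end{proof}

\subsection{The $V$-Filtration and Hodge Ideals.}
The $V$-filtration of the Brieskorn lattice induces a finite decreasing filtration of $Q_f$ by ideals $V^\alpha Q_f$, $\alpha\in\QQ$; see \cite{SS,JKSY}. The multiplicity of $\alpha$ as a \textit{spectral number} is $\dim_\CC V^\alpha Q_f/V^{>\alpha}Q_f$. We use the indexing for which the spectral numbers lie in $(0,n)$. Let $V_R^\alpha\supseteq J_R$ be the ideal of $R$ such that $V_R^\alpha/J_R$ is the image of $V^\alpha Q_f$ in $R/J_R$, and define $V_R^{>\alpha}$ in the same way.

The Hodge ideals $I_p(f)\subseteq S_0$ are defined by the formula $F_pS_0[f^{-1}]=I_p(f)f^{-p-1}$, where $F$ is Saito's Hodge filtration \cite{MP}. They are trivial away from the singular point. We need the following facts.

\begin{enumerate}
\item[(V1)] The spectral numbers $\alpha$ and $n-\alpha$ have the same multiplicity \cite{SS}.
\item[(V2)] If $f$ is weighted homogeneous of degree $1$ with weights $w_i$, then $V^\alpha Q_f$ is spanned by the monomials $x^\nu$ with $\sum w_i(\nu_i+1)\geq\alpha$ \cite{SS,Sa}.
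\item[(V3)] If $g$ has an isolated critical point and is written in new variables, then $Q_{f+g}=Q_f\otimes Q_g$ and $V^\gamma Q_{f+g}=\sum_{\alpha+\beta=\gamma}V^\alpha Q_f\otimes V^\beta Q_g$ \cite{SS,MSS}.
\item[(V4)] We have $I_p(f)R+J_R=V_R^{p+1}$. Indeed, $I_p(f)$ agrees modulo $f$ with the step of index $p+1$ of the microlocal $V$-filtration \cite[Theorem 1]{Sa}, \cite{MP2}, and the microlocal filtration induces $V$ on $Q_f$ \cite[Proposition 1.4]{JKSY}.
\end{enumerate}

\begin{lemma}\label{squares}
Let $R^\sharp=S[\![z]\!]/(f+z^2)$. The ideals $\ca(R^\sharp)$, $\Jabs_{R^\sharp}$ and $V_{R^\sharp}^{\alpha+1/2}$ are the preimages of $\ca(R)$, $\Jabs_R$ and $V_R^\alpha$ under the map $R^\sharp\to R^\sharp/(z)=R$.
\end{lemma}

\begin{proof}
All three ideals contain $z$. Their images in $R$ are as stated by \cite[Theorem 5.4]{E}, by the definition, and by (V3), respectively.
\end{proof}

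\subsection{Chern Characters of Matrix Factorizations.}\label{bulk}
Suppose that $n$ is even. The Grothendieck residue gives a nondegenerate symmetric form $\langle-,-\rangle$ on $Q_f$ with $\langle a,b\rangle=\langle 1,ab\rangle$. If $M\in\MCM(R)$ corresponds to the matrix factorization $\delta$, then its \textit{boundary-bulk map} is the $S$-linear map
\[
\beta_M:\sEnd_R(M)\to Q_f,\qquad \beta_M(\varphi)=\str(\partial_n\delta\cdots\partial_1\delta\cdot\varphi),
\]
and its Chern character is $\ch M=\beta_M(\id)$ \cite{PV}. As $f\cdot\ch M=0$, the number $\langle r,\ch M\rangle$ makes sense for $r\in R$. The Euler form on $K_0(\sMCM(R))$ is
\[
\chi(M,N)=\dim_\CC\sHom_R(M,N)-\dim_\CC\Ext^1_R(M,N).
\]
We will use three results about these objects.

\begin{enumerate}
\item[(B1)] The Kapustin--Li form $(\varphi,\psi)\mapsto\langle1,\beta_M(\varphi\psi)\rangle$ on $\sEnd_R(M)$ is nondegenerate \cite{Mu,DM}.
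\item[(B2)] Up to a sign depending only on $n$, the number $\langle\beta_M(\varphi),\ch N\rangle$ is the trace of $\varphi$ on $\sHom_R(M,N)$ minus its trace on $\Ext^1_R(M,N)$. In particular, $\langle\ch M,\ch N\rangle=\pm\chi(M,N)$ \cite[Theorem 4.1.4]{PV}.
\item[(B3)] If $\gamma\in K_0(\sMCM(R))$ and $\chi(\gamma,-)=0$, then $\ch\gamma=0$ \cite{BW}.
\end{enumerate}

Brown and Walker state (B3) over a smooth $\CC$-algebra and for the Chern character in periodic cyclic homology. This implies the version above. Indeed, by Elkik's theorem \cite{Elk}, the class $\gamma$ comes from an \'etale neighbourhood of the origin on which $f$ has no other critical point. Negative cyclic homology, which here is the completed Brieskorn lattice, embeds in periodic cyclic homology. So the Chern character vanishes in negative cyclic homology, and hence in its quotient $Q_f$.

\begin{definition}
For arbitrary $n$, choose $l\geq0$ with $n+l$ even. We let $\rho(f)$ be the rank of the Euler form of $f+z_1^2+\cdots+z_l^2$.
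\end{definition}

This number does not depend on $l$, by Kn\"orrer periodicity \cite{Kn}. It is also the rank of Hochster's theta pairing, since $\chi(M,N)=\theta(M^*,N)$ \cite[Section 1]{BvS}.

\section{Examples}

Before turning to the proof, we work out what Theorem \ref{maintheorem} says in some cases. The proof does not use this section.

\begin{example}\label{brieskorn}
Let $f=x_1^{a_1}+\cdots+x_n^{a_n}$ with pairwise coprime exponents $a_i\geq2$. The spectral numbers are the sums $\sum k_i/a_i$ with $0<k_i<a_i$. If such a sum were $n/2$, then coprimality would force $a_i\mid 2k_i$ for each $i$. Every $a_i$ would then be even, which is impossible. Therefore
\[
\ca(R)=J_R+\Big(x^\nu\;:\;\sum_i\frac{\nu_i+1}{a_i}>\frac n2\Big).
\]
For $n=2$ this is the conductor. For $f=x^3+y^4+z^5$ we get
\[
\ca(R)=(x^2,\ y^3,\ z^4,\ xy^2,\ xyz,\ xz^2,\ y^2z^2,\ yz^3).
\]
This ideal has colength $12$, while $\mu=24$.
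\end{example}

\begin{example}\label{cones}
Let $f$ be homogeneous of degree $e\geq3$, and let $\sigma=n(e-2)$ be the degree of the socle of $Q_f$. By (V2), we have $V_R^{n/2}=J_R+\mm^{\lceil\sigma/2\rceil}$. If $\sigma$ is odd and $f$ has algebraic coefficients, then
\[
\ca(R)=J_R+\mm^{(\sigma+1)/2}.
\]
Suppose instead that the coefficients of all monomials of degree $e$ in $f$ are algebraically independent over $\QQ$. Then each of these monomials is of the form $f^D$, so $\Jabs_R=J_R+\mm^e$. If $\sigma\geq2e$, this ideal contains $V_R^{n/2}$, and therefore
\[
\ca(R)=J_R+\mm^e.
\]
For $n=e=5$, the Hilbert function of $Q_f$ begins $1,5,15,35,65,101,135,155$. The two ideals are $J_R+\mm^8$ and $J_R+\mm^5$, of colengths $512$ and $121$. The phenomenon already occurs for surfaces, with $n=3$ and $e=7$. Both kinds of forms are Zariski dense, so the colength of $\ca(R)$ is not a constructible function of $f$.
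\end{example}

\begin{example}\label{quartic}
Let $f$ define a smooth quartic surface $Z\subset\mathbb P^3$. Then $V_R^2+\Jabs_R=J_R+\mm^4$, which has colength $1+4+10+16=31$. By Proposition \ref{cycles}, we have $\rho(f)=\operatorname{rank}\operatorname{Pic}Z-1$. Hence
\[
\dim_\CC\frac{R}{\ca(R)}=30+\operatorname{rank}\operatorname{Pic}Z .
\]
\end{example}

\section{Traces of Endomorphisms}\label{traces}

In this section $n=2q+2$ with $q\geq1$, so that $R_0$ has dimension $d=2q+1$. Let $U$ be its punctured spectrum. The module
\[
\Hd=H^{2q}(U,\OO_U)=H^d_\mm(R_0)
\]
is the injective hull of the residue field, and $H^i(U,\OO_U)=0$ for $0<i<2q$. A module $M\in\MCM(R_0)$ restricts to a vector bundle on $U$, which we denote by $\MM$.

\subsection{Differential Forms on the Punctured Spectrum.}
Let $k$ be $\QQ$ or $\CC$. The sheaf $\widetilde\Omega^p_k=\Omega^p_{S_0/k}\otimes_{S_0}\OO_U$ is free, possibly of infinite rank, and $df$ is locally part of a basis of $\widetilde\Omega^1_k$. So we have exact sequences
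\begin{equation}\label{conormal}
0\to\Omega^{p-1}_{U/k}\xrightarrow{\;df\wedge\;}\widetilde\Omega^p_k\to\Omega^p_{U/k}\to0 .
\end{equation}
Composing the connecting maps for $p=q,\ldots,1$ gives an $R_0$-linear map
\[
\kappa_k:H^q(U,\Omega^q_{U/k})\to\Hd .
\]
The map $\kappa_\QQ$ is the natural map $H^q(U,\Omega^q_{U/\QQ})\to H^q(U,\Omega^q_{U/\CC})$ followed by $\kappa_\CC$.

\begin{lemma}\label{kappa}
The maps $\kappa_\CC$ and $\kappa_\QQ$ are injective. Their images are $(0:_\Hd J)$ and $(0:_\Hd\Jabs)$, respectively.
\end{lemma}

\begin{proof}
For $1\leq p\leq q$ and $j=2q-p$, consider the exact sequence
\[
H^j(U,\widetilde\Omega^p_k)\to H^j(U,\Omega^p_{U/k})\to H^{j+1}(U,\Omega^{p-1}_{U/k})\to H^{j+1}(U,\widetilde\Omega^p_k).
\]
Cohomology on $U$ commutes with direct sums. Hence the first term vanishes, and so does the last unless $p=1$. It follows that $\kappa_k$ is an isomorphism onto the kernel of the map $\Hd\to\Hd\otimes_{S_0}\Omega^1_{S_0/k}$ given by $h\mapsto h\otimes df$. This kernel is the submodule annihilated by the coordinates of $df$ in a basis. For $k=\CC$ these generate $J$. For $k=\QQ$ they generate $\Jabs$, because $\Omega^1_{S_0/\QQ}=\Omega^1_{S_0/\CC}\oplus(S_0\otimes_\CC\Omega^1_{\CC/\QQ})$.
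\end{proof}

\subsection{Traces and Duality.}
Let $W$ be an essentially smooth $\CC$-scheme and $\FF$ a vector bundle on $W$, with Atiyah class $\At(\FF)\in\Ext^1(\FF,\FF\otimes\Omega^1_{W/\CC})$; see \cite{BF}. For an endomorphism $\varphi$ of $\FF$, we put
\[
c(\FF,\varphi)=\tr\big(\varphi\cdot\At(\FF)^q\big)\in H^q(W,\Omega^q_{W/\CC}).
\]
This class commutes with pullback and vanishes if $\FF$ is free. It is additive on short exact sequences of bundles with endomorphism: in local frames adapted to the subbundle, both $\varphi$ and the \v{C}ech cocycle for $\At(\FF)$ are block triangular.

For $M\in\MCM(R_0)$, restriction to $U$ followed by the trace gives a map $\Tr:\Ext^{2q}_{R_0}(M,M)\to\Hd$. Let $\eta\in\Ext^2_{R_0}(M,M)$ be the periodicity operator of \cite{Eis}. It commutes with endomorphisms, and multiplication by $\eta^q$ is an isomorphism $\sEnd_{R_0}(M)\to\Ext^{2q}_{R_0}(M,M)$. We obtain an $R_0$-linear map
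\[
\tau_M:\sEnd_{R_0}(M)\to\Hd,\qquad\tau_M(\varphi)=\Tr(\varphi\eta^q),
\]
which vanishes on commutators.

\begin{lemma}\label{atiyah}
We have $\kappa_\CC(c(\MM,\varphi))=\pm\, q!\,\tau_M(\varphi)$.
\end{lemma}

\begin{proof}
Let $F_\bullet$ be the periodic free resolution of $M$ given by a matrix factorization $\delta$ over $S_0$. Up to sign, the class $\At(\MM)^p$ is represented by the matrices of forms $(d\delta)^p:F_{i+p}\to F_i\otimes\Omega^p_{U/\CC}$. The same matrices give a lift with values in $\widetilde\Omega^p_\CC$. From $\delta\,d\delta+d\delta\,\delta=df$ we get, by telescoping,
\[
\delta(d\delta)^p-(-1)^p(d\delta)^p\delta=\sum_{i=0}^{p-1}(-1)^i(d\delta)^i\,df\,(d\delta)^{p-1-i}=p\,df\wedge(d\delta)^{p-1}.
\]
The left side is defined on $F_{i+p+1}$, and the right side is read through the periodicity identification $F_{i+p+1}=F_{i+p-1}$. So the connecting map of \eqref{conormal} takes $\At(\MM)^p$ to $\pm p\At(\MM)^{p-1}\eta$. Connecting maps commute with Yoneda products and with traces up to sign, and the formula follows by iteration.
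\end{proof}

The next lemma is a form of Auslander duality \cite{Aus}; see also \cite{Mu}. We include a proof because we need it for this particular trace.

\begin{lemma}\label{duality}
Let $\varphi\in\sEnd_{R_0}(M)$. If $\tau_M(\alpha\varphi)=0$ for all $\alpha\in\sEnd_{R_0}(M)$, then $\varphi=0$.
\end{lemma}

\begin{proof}
Put $L=\End_{R_0}(M)$. The complex $R\Gamma_\mm M$ has cohomology only in degree $d$, so $\Ext^{d-1}_{R_0}(M,R\Gamma_\mm M)=0$. Therefore the restriction map
\[
\Ext^{d-1}_{R_0}(M,M)\to\Ext^{d-1}_U(\MM,\MM)=H^d_\mm(L)
\]
is injective. By local duality, every nonzero element of $H^d_\mm(L)$ has nonzero image in $\Hd$ under some linear form $L\to R_0$. The trace form $L\to\Hom_{R_0}(L,R_0)$ is an isomorphism, because it is one on $U$ and both modules have depth at least two. So every linear form is $\tr(\alpha\,\cdot)$ for some $\alpha\in L$. The hypothesis now gives $\varphi\eta^q=0$, and hence $\varphi=0$.
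\end{proof}

\begin{definition}
Let $(A,\mm)$ be a local ring. A polynomial $z^k+a_1z^{k-1}+\cdots+a_k\in A[z]$ is distinguished if all $a_i$ lie in $\mm$. An endomorphism of an $A$-module, or of a sheaf on an $A$-scheme, is distinguished if it satisfies a distinguished polynomial.
\end{definition}

\begin{proposition}\label{annihilatoroftraces}
The ideal $\ca^+(R_0)$ is the annihilator of the set of classes $c(\MM,\varphi)$, where $M\in\MCM(R_0)$ and $\varphi$ is a distinguished endomorphism of $M$.
\end{proposition}

\begin{proof}
By Lemmas \ref{kappa} and \ref{atiyah}, we may replace $c(\MM,\varphi)$ by $\tau_M(\varphi)$. Write $\Lambda=\sEnd_{R_0}(M)$.

A distinguished endomorphism $\varphi$ is nilpotent in $\Lambda$. The algebra $\Lambda/\rad\Lambda$ is a product of matrix algebras over $\CC$, so its nilpotent elements are sums of commutators. Hence $\tau_M(\varphi)\in\tau_M(\rad\Lambda)$, and this set is killed by $\ca^+(R_0)$.

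Conversely, suppose that $r$ kills all the classes, and let $\psi\in\rad\Lambda$. We may assume that $M$ has no free summand. For any $\alpha\in\Lambda$, the element $\alpha\psi$ is nilpotent. Thus a power of any lift $\varphi\in\End_{R_0}(M)$ of $\alpha\psi$ factors through a free module, and so maps $M$ into $\mm M$. By the Cayley--Hamilton theorem, $\varphi$ is distinguished. Therefore $\tau_M(\alpha\cdot r\psi)=0$ for all $\alpha$, and Lemma \ref{duality} gives $r\psi=0$.
\end{proof}

\section{Traces and Du Bois Cohomology}\label{ktheory}

In this section $(A,\mm)$ is the local ring of a complex variety of dimension at least two at a normal isolated singular point $x$, and $q\geq1$ is any integer. Put $X=\Spec A$. Choose a projective resolution $\pi:Y\to X$ which is an isomorphism over $X\setminus\{x\}$ and for which $E=\pi^{-1}(x)_{\mathrm{red}}$ is a simple normal crossing divisor, with components $E_i$. We write $E_I=\bigcap_{i\in I}E_i$ and $E_\emptyset=Y$.

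For $k=\QQ$ or $\CC$, let $\WW^p_k$ be the kernel of the first map in the complex
\begin{equation}\label{strata}
\Omega^p_{Y/k}\to\bigoplus_{|I|=1}\Omega^p_{E_I/k}\to\bigoplus_{|I|=2}\Omega^p_{E_I/k}\to\cdots .
\end{equation}
For $k=\CC$, this complex is the usual resolution of $\WW_\CC^p=\Omega^p_{Y/\CC}(\log E)(-E)$ \cite[Section 7.3]{PS}. On an essentially smooth $\CC$-scheme $W$, the sheaf $\Omega^p_{W/\QQ}$ has a natural finite filtration with quotients $\Omega^i_{\CC/\QQ}\otimes_\CC\Omega^{p-i}_{W/\CC}$. Filtering \eqref{strata} in this way shows that it is also a resolution for $k=\QQ$. It shows as well that there is an exact sequence
\begin{equation}\label{absolute}
0\to\mathcal K\to\WW^q_\QQ\to\WW^q_\CC\to0,
\end{equation}
where $\mathcal K$ has a finite filtration with quotients $\Omega^i_{\CC/\QQ}\otimes_\CC\WW^{q-i}_\CC$ for $1\leq i\leq q$.

\begin{theorem}\label{tracetheorem}
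Let $T\subseteq H^q(Y,\Omega^q_{Y/\CC})$ be the subgroup generated by the classes $c(\FF,\varphi)$, where $\FF$ is a vector bundle on $Y$ and $\varphi$ is a distinguished endomorphism. Then $T$ is the image of the natural map
\[
H^q(Y,\WW^q_\QQ)\to H^q(Y,\Omega^q_{Y/\CC}).
\]
\end{theorem}

Note that $T$ is a $\CC$-subspace, since we can rescale $\varphi$. The proof combines two known ideas. Endomorphisms are recorded in $K_1$ by the automorphisms $1-t\varphi$, as in Grayson's work \cite{G}. Du Bois cohomology is reached from $K$-theory by descent, as in the computation of Bass' groups $NK_*$ by Corti\~nas, Haesemeyer, Walker and Weibel \cite{CHWW}, which is the closest earlier result.

\subsection{The Dennis Trace.}
We write $K$, $HN$ and $HH$ for nonconnective $K$-theory, negative cyclic homology and Hochschild homology. The last two are always taken over $\QQ$. The Dennis trace $\dtr$ is the composition of the natural maps $K\to HN\to HH$. We use the following facts about schemes essentially of finite type over $\CC$.

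\begin{enumerate}
\item[(K1)] The formula $a_0\otimes\cdots\otimes a_p\mapsto\frac1{p!}a_0\,da_1\cdots da_p$ defines a natural multiplicative map $HH(W)\to\bigoplus_pR\Gamma(W,\Omega^p_{W/\QQ})[p]$. It is an equivalence if $W$ is regular. It takes Connes' operator, which factors naturally as $HH[1]\to HN\to HH$, to the de Rham differential. See \cite{Wei,Kel}.
\item[(K2)] The Dennis trace is multiplicative. Under (K1), and up to the usual sign conventions, it sends a unit $u$ to $du/u$ and a line bundle $\mathcal L$ to $\exp c_1(\mathcal L)$ \cite{Wei}.
\item[(K3)] The homotopy fibre $K^{\inf}$ of $K\to HN$ takes abstract blow-up squares to homotopy cartesian squares \cite[Theorem 4.6]{CHSW}. In particular, it is insensitive to nilpotents and satisfies Mayer--Vietoris for closed covers.
\end{enumerate}

Let $A\loc$ be the localization of $A[t]$ at the multiplicative set $1+\mm A[t]$, and for an $A$-scheme $W$ put $W\loc=W\times_X\Spec A\loc$. The ideal $\mm A\loc$ lies in the Jacobson radical of $A\loc$, and the quotient by it is $\CC[t]$. In particular, $E_I\loc=E_I\times\mathbb A^1$ for $I\neq\emptyset$. Setting $t=0$ defines a section $W\to W\loc$.

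Suppose that $W$ is regular and of finite type over $A$. Taking the coefficient of $dt$ in a form and then setting $t=0$ gives, by (K1), a map $\partial:HH(W\loc)\to HH(W)[1]$ which is natural in $W$. We define
\[
\Delta:K_1(W\loc)\xrightarrow{\;\dtr\;}HH_1(W\loc)\xrightarrow{\;\partial\;}HH_0(W)=\bigoplus_pH^p(W,\Omega^p_{W/\QQ})\to H^q(W,\Omega^q_{W/\CC}).
\]
This map vanishes on classes pulled back from $K_1(W)$.

Let $\FF$ be a coherent sheaf on $W$, and let $\varphi$ be an endomorphism satisfying a distinguished polynomial $z^k+a_1z^{k-1}+\cdots+a_k$. Then $1-t\varphi$ divides $1+a_1t+\cdots+a_kt^k$, so it is an automorphism of the pullback of $\FF$ to $W\loc$. As $W\loc$ is regular, this automorphism defines a class
\[
\{\FF,\varphi\}\in K_1(W\loc).
\]
These classes are additive on short exact sequences.

\begin{lemma}\label{symbol}
If $\FF$ is a vector bundle on $Y$ and $\varphi$ is distinguished, then $\Delta\{\FF,\varphi\}=\pm\frac1{q!}c(\FF,\varphi)$, with a sign depending only on $q$.
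\end{lemma}

\begin{proof}
We use a splitting principle. The complete flags in the fibres of $\FF$ which are stable under $\varphi$ form a scheme which is projective and surjective over $Y$. Take the closure of a closed point of its generic fibre and resolve the singularities. This gives a projective, surjective and generically finite map $g:Y'\to Y$, with $Y'$ regular, such that $g^*\FF$ has a $\varphi$-stable complete flag of subbundles.

The map $g^*$ is injective on $H^q(Y,\Omega^q_{Y/\CC})$. Indeed, Grothendieck duality gives a trace $Rg_*\Omega^q_{Y'/\CC}\to\Omega^q_{Y/\CC}$, whose composition with $g^*$ is multiplication by $\deg g$ at the generic point, and hence everywhere. Both sides of the formula are natural and additive. So it is enough to treat a line bundle $\mathcal L$ on $Y'$ whose endomorphism is a function $a$. In this case (K2) gives
\[
\dtr\{\mathcal L,a\}=\exp c_1(\mathcal L)\cdot\frac{-a\,dt-t\,da}{1-ta}.
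\]
Thus $\Delta\{\mathcal L,a\}=\pm\, a\,c_1(\mathcal L)^q/q!$, as required.
\end{proof}

\begin{remark}\label{resolve}
Let $P\in A[z]$ be distinguished. Every coherent $\OO_Y[z]/(P)$-module has a finite resolution by coherent $\OO_Y[z]/(P)$-modules which are locally free over $\OO_Y$. To see this, resolve by modules of the form $\mathcal V\otimes\OO_Y[z]/(P)$, with $\mathcal V$ a vector bundle. Since $Y$ is regular, the syzygy after $\dim Y$ steps is locally free over $\OO_Y$.
\end{remark}

\begin{lemma}\label{generation}
The image of $\Delta:K_1(Y\loc)\to H^q(Y,\Omega^q_{Y/\CC})$ is $T$.
\end{lemma}

\begin{proof}
By Lemma \ref{symbol} and Remark \ref{resolve}, it suffices to show that $K_1(Y\loc)$ is generated by $K_1(Y)$ and the classes $\{\FF,\varphi\}$ with $\FF$ coherent.

Let $\mathcal S$ be the category of coherent sheaves on $Y\times\mathbb A^1$ which are killed by an element of $1+\mm A[t]$. Quillen's localization and homotopy theorems \cite{Q} give an exact sequence
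\[
K_1(Y)\to K_1(Y\loc)\to K_0(\mathcal S).
\]
Let $\GG\in\mathcal S$, viewed as an $\OO_Y[t]$-module. It is killed by a polynomial $1+a_1t+\cdots+a_kt^k$ with all $a_i\in\mm$. So $t$ is invertible on $\GG$, and $\varphi=t^{-1}$ is distinguished. Choose a coherent $\OO_Y$-submodule which generates $\GG$ over $\OO_Y[t]$, and let $\FF$ be the $\OO_Y[\varphi]$-submodule that it generates. Then $\FF$ is coherent over $\OO_Y$ and $\GG=\FF[\varphi^{-1}]$. Thus we have an exact sequence
\[
0\to\FF[t]\xrightarrow{\;1-t\varphi\;}\FF[t]\to\GG\to0 .
\]
It shows that the boundary of $\{\FF,\varphi\}$ is $\pm[\GG]$. Since the classes $[\GG]$ generate $K_0(\mathcal S)$, the claim follows.
\end{proof}

\subsection{Descent.}
For $G=K$, $HN$, $HH$ or $K^{\inf}$, we put
\[
G(Y;E)=\operatorname{fib}\Big(G(Y)\to\holim_{I\neq\emptyset}G(E_I)\Big),
\]
and we define $G(Y\loc;E\loc)$ in the same way. By (K1) and \eqref{strata},
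\[
HH_0(Y;E)=\bigoplus_pH^p(Y,\WW^p_\QQ).
\]
By naturality, $\partial$ induces a map $HH_1(Y\loc;E\loc)\to HH_0(Y;E)$.

\begin{proof}[Proof of Theorem \ref{tracetheorem}]
By Lemma \ref{generation}, we have to compare the image of $\Delta$ with that of $H^q(Y,\WW^q_\QQ)$.

Let $\xi\in K_1(Y\loc)$. Subtracting a class pulled back from $Y$ does not change $\Delta(\xi)$, so we may assume that $\xi$ vanishes at $t=0$. For $I\neq\emptyset$, restriction to $t=0$ is an equivalence $K(E_I\times\mathbb A^1)\to K(E_I)$, as $E_I$ is smooth. Hence $\xi$ maps to zero in $\pi_1\holim_{I\neq\emptyset}K(E_I\loc)$, and so it lifts to $K_1(Y\loc;E\loc)$. Applying $\partial\circ\dtr$ to a lift shows that $\Delta(\xi)$ comes from $H^q(Y,\WW^q_\QQ)$.

For the converse, let $G(X\loc,x\loc)$ be the fibre of $G(A\loc)\to G(\CC[t])$. Apply (K3) to the resolution $Y\loc\to X\loc$ and, inductively, to the cover of $E\loc$ by its components. We find that
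\[
K^{\inf}(X\loc,x\loc)\to K^{\inf}(Y\loc;E\loc)
\]
is an equivalence. In other words, the square
\[
\xymatrix{
K(X\loc,x\loc)\ar[r]\ar[d] & HN(X\loc,x\loc)\ar[d]\\
K(Y\loc;E\loc)\ar[r] & HN(Y\loc;E\loc)
}
\]
is homotopy cartesian. The map $A\loc\to\CC[t]$ is a split surjection, so $K_0(X\loc,x\loc)$ is the kernel of the map it induces on $K_0$. This kernel is zero, because $\mm A\loc$ lies in the Jacobson radical. The Mayer--Vietoris sequence of the square therefore gives a surjection
\begin{equation}\label{surjection}
K_1(Y\loc;E\loc)\oplus HN_1(X\loc,x\loc)\twoheadrightarrow HN_1(Y\loc;E\loc).
\end{equation}

Now let $\omega\in H^q(Y,\WW^q_\QQ)\subseteq HH_0(Y;E)$. Pull it back to $Y\loc$ and multiply by $t$. By (K1), the class
\[
d(t\omega)=dt\wedge\omega+t\,d\omega\in HH_1(Y\loc;E\loc)
\]
lifts to $HN_1(Y\loc;E\loc)$. Apply \eqref{surjection} to a lift and then map to $HH_1(Y\loc)$. We obtain an equality
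\[
d(t\omega)=\dtr(\xi)+\pi^*\zeta
\]
with $\xi\in K_1(Y\loc)$ and $\zeta\in HH_1(A\loc)=\Omega^1_{A\loc/\QQ}$. The class $\pi^*\zeta$ lies in the summand $H^0(Y\loc,\Omega^1_{Y\loc/\QQ})$. As $q\geq1$, the class $\partial\pi^*\zeta$ has no component in $H^q(Y,\Omega^q_{Y/\QQ})$. Since $\partial\,d(t\omega)=\omega$, we conclude that $\Delta(\xi)$ is the image of $\omega$.
\end{proof}

\section{Isolated Hypersurface Singularities}

\subsection{The Annihilator of the Radical.}
We return to the setting of Section \ref{traces}, so $n=2q+2\geq4$, and we apply Section \ref{ktheory} to $A=R_0$. We identify $U$ with $Y\setminus E$. For $k=\QQ$ or $\CC$, put
\[
N_k=\operatorname{im}\big(H^q(Y,\WW^q_k)\to H^q(U,\Omega^q_{U/\CC})\big).
\]

\begin{lemma}\label{transfer}
The ideal $\ca^+(R_0)$ is the annihilator of $N_\QQ$.
\end{lemma}

\begin{proof}
By Theorem \ref{tracetheorem}, the group $N_\QQ$ is the restriction of $T$ to $U$. By Proposition \ref{annihilatoroftraces}, it is enough to show that this restriction is generated by the classes $c(\MM,\varphi)$ with $M\in\MCM(R_0)$ and $\varphi$ distinguished.

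Given such a pair $(M,\varphi)$, resolve $(\pi^*M,\varphi)$ as in Remark \ref{resolve}. By additivity, $c(\MM,\varphi)$ is the restriction of an element of $T$.

Conversely, let $\FF$ be a vector bundle on $Y$ with an endomorphism $\varphi$ satisfying a distinguished polynomial $P$. Then $H^0(Y,\FF)$ is a finitely generated module over $B=R_0[z]/(P)$, and it agrees with $\FF$ on $U$. Let $M$ be its $d$th syzygy over $B$. Since $B$ is free over $R_0$, we have $M\in\MCM(R_0)$. The class $c$ is additive and vanishes on free sheaves, so $c(\FF,\varphi)|_U=(-1)^dc(\MM,z)$.
\end{proof}

To compute $N_\CC$, we use the comparison between the Hodge and pole order filtrations from \cite{MOPW}.

\begin{lemma}\label{hodge}
We have $\kappa_\CC(N_\CC)=(0:_\Hd I_q(f)R_0+J)$. Moreover, $H^{q+1}_E(Y,\WW^p_\CC)=0$ for $0\leq p<q$.
\end{lemma}

\begin{proof}
Let $\DB^p$ be the $p$th Du Bois complex of $X$. There is a map $R\pi_*\WW^p_\CC\to\DB^p$ which is an isomorphism for $p\geq1$ and has cone $\CC_x$ for $p=0$ \cite[Example 7.25]{PS}. Give $S_0[f^{-1}]/S_0$ the filtration induced by the Hodge filtration, with graded pieces $\Gr^F_j$, and consider the graded de Rham complex
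\[
C_p=\big[\,\Omega^{n-p}_{S_0/\CC}\otimes\Gr^F_0\to\Omega^{n-p+1}_{S_0/\CC}\otimes\Gr^F_1\to\cdots\to\Omega^n_{S_0/\CC}\otimes\Gr^F_p\,\big],
\]
placed in degrees $-p,\ldots,0$. By \cite[Lemma 2.2]{MOPW},
\[
\DB^p\cong\RHom_{S_0}(C_p,\Omega^n_{S_0/\CC})[p+1].
\]
By local duality, $H^i_\mm(\DB^p)$ is therefore the Matlis dual of $H^{d-i-p}(C_p)$. For $i=q+1$ and $p<q$, this is $H^{q-p}(C_p)=0$. This proves the second assertion; for $p=0$, note that $\CC_x$ has no local cohomology in degrees $q$ and $q+1$.

Let $C'$ be defined like $C_q$, but with the pole order filtration, whose $j$th step is generated by $f^{-j-1}$. Its terms are free $R_0$-modules. Its last differential sends $\omega/f^q$ to $-q\,df\wedge\omega/f^{q+1}$, so $H^0(C')\cong R_0/J$. The Hodge filtration is contained in the pole order filtration, and the two agree away from the closed point. So we have a map $C_q\to C'$ which is an isomorphism on $U$. By the definition of the Hodge ideal,
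\[
\operatorname{coker}\big(H^0(C_q)\to H^0(C')\big)\cong R_0/(I_q(f)R_0+J).
\]

Put $G=\RHom_{S_0}(C',\Omega^n_{S_0/\CC})[q+1]$. The dual map $G\to\DB^q$ is an isomorphism on $U$, and $G$ has cohomology only in degrees $-q,\ldots,0$. As $q\geq1$, it follows that
\[
H^q(U,\Omega^q_{U/\CC})\cong H^q(U,G)\cong H^{q+1}_\mm(G).
\]
By the local cohomology sequence of $\DB^q$, the submodule $N_\CC$ corresponds to the kernel of $H^{q+1}_\mm(G)\to H^{q+1}_\mm(\DB^q)$. This map is the Matlis dual of $H^0(C_q)\to H^0(C')$. Hence $N_\CC$ is isomorphic to the Matlis dual of $R_0/(I_q(f)R_0+J)$. A submodule of $\Hd$ of finite length is determined by its annihilator, and $\kappa_\CC$ is injective. The first assertion follows.
\end{proof}

\begin{theorem}\label{radicaltheorem}
Suppose that $n=2q+2\geq4$. Then
\[
\ca^+(R)=I_q(f)R+\Jabs_R=V_R^{n/2}+\Jabs_R .
\]
\end{theorem}

\begin{proof}
We claim that $N_\QQ$ is the intersection of $N_\CC$ with the image of $H^q(U,\Omega^q_{U/\QQ})$. It is clearly contained in both. Conversely, let $\omega\in H^q(Y,\WW^q_\CC)$ be a class whose restriction to $U$ lifts to $H^q(U,\Omega^q_{U/\QQ})$. By \eqref{absolute}, the obstruction to lifting $\omega$ to $H^q(Y,\WW^q_\QQ)$ is an element of $H^{q+1}(Y,\mathcal K)$, and this element vanishes on $U$. So it comes from $H^{q+1}_E(Y,\mathcal K)$. The sheaf $\mathcal K$ is filtered by direct sums of copies of the sheaves $\WW^p_\CC$ with $p<q$, so this group is zero by Lemma \ref{hodge}. This proves the claim.

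Lemmas \ref{kappa} and \ref{hodge} now give
\[
\kappa_\CC(N_\QQ)=(0:_\Hd I_q(f)R_0+J)\cap(0:_\Hd\Jabs)=(0:_\Hd I_q(f)R_0+\Jabs).
\]
By Lemma \ref{transfer} and Matlis duality, $\ca^+(R_0)=I_q(f)R_0+\Jabs$. We finish by Lemma \ref{completion} and (V4).
\end{proof}

\subsection{The Cohomology Annihilator.}

\begin{theorem}\label{maintheorem}
Let $R=\CC[\![x_1,\ldots,x_n]\!]/(f)$ be an isolated singularity. Then
\[
V_R^{>n/2}+\Jabs_R\ \subseteq\ \ca(R)\ \subseteq\ V_R^{n/2}+\Jabs_R ,
\]
and the second inclusion has colength $\rho(f)$. If $n\geq4$ is even, then
\[
\ca(R)=\{\,r\in V_R^{n/2}+\Jabs_R \;:\; \langle r,\ch M\rangle=0\text{ for all }M\in\MCM(R)\,\}.
\]
\end{theorem}

\begin{proof}
Suppose first that $n\geq4$ is even. Let $\mathcal N\subseteq Q_f$ be the sum of the spaces $\beta_M(\rad\sEnd_R(M))$, and let $\mathcal C\subseteq Q_f$ be the $\CC$-span of the classes $\ch M$, where $M$ runs over $\MCM(R)$. By (B1), an element $r$ kills a two-sided ideal $\mathfrak a$ of $\sEnd_R(M)$ if and only if $\langle r,\beta_M(\mathfrak a)\rangle=0$. So $r\in\ca^+(R)$ if and only if $r$ is orthogonal to $\mathcal N$. Since $R$ is complete, an indecomposable $M$ has
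\[
\sEnd_R(M)=\CC\cdot\id+\rad\sEnd_R(M).
\]
So $r\in\ca(R)$ if and only if $r$ is orthogonal to $\mathcal N+\mathcal C$. Together with Theorem \ref{radicaltheorem}, this proves the formula for $\ca(R)$. It also shows that
\[
\dim_\CC\ca^+(R)/\ca(R)=\dim_\CC\mathcal C/(\mathcal C\cap\mathcal N).
\]

The Euler form is integer valued, so its radical on $K_0(\sMCM(R))\otimes\CC$ is spanned by integral classes. By (B2) and (B3), this radical is the kernel of $\ch$. Hence $\mathcal C$ has dimension $\rho(f)$, and the residue pairing is nondegenerate on $\mathcal C$. On the other hand, a nilpotent operator has trace zero, so $\mathcal N$ is orthogonal to $\mathcal C$ by (B2). Therefore $\mathcal C\cap\mathcal N=0$, and the colength is $\rho(f)$.

By Lemma \ref{squares}, the second inclusion and the statement on its colength now hold for all $n$. By the same lemma, \eqref{sandwich} and Theorem \ref{radicaltheorem}, we also have
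\begin{equation}\label{almost}
\mm\cdot V_R^{n/2}\subseteq\ca(R)
\end{equation}
for all $n$ and all $f$.

It remains to show that $V_R^{>n/2}\subseteq\ca(R)$. Let $r\in S$ have its class in $V^{>n/2}Q_f$. Choose $k\geq2$ such that this class lies in $V^{n/2+1/(2k)}Q_f$, and put $g=f+y^{2k}$. By (V2) and (V3), we have $ry^{k-2}\in V^{(n+1)/2}Q_g$. By \eqref{almost} for $g$, multiplication by $ry^{k-1}$ is nullhomotopic on every matrix factorization of $g$.

Let $\delta$ be a matrix factorization of $f$, and let $\delta'$ be its tensor product with the factorization $y^k\cdot y^k$ of $y^{2k}$. Then $ry^{k-1}=\delta'h'+h'\delta'$ for some odd $h'$. Modulo $y^k$, the matrix $\delta'$ is the direct sum of $\delta$ and its shift, and it does not involve $y$. Taking the coefficient of $y^{k-1}$ in the first diagonal block gives an equation $r=\delta h+h\delta$. As $\delta$ was arbitrary, $r$ maps into $\ca(R)$.
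\end{proof}

\section{The Milnor--Jung Formula and Algebraic Cycles}

\subsection{Buchweitz's Observation in Higher Dimension.}
Let $s$ be the multiplicity of $n/2$ as a spectral number of $f$. Let $\varepsilon$ be the dimension of the ideal of $Q_f/V^{n/2}Q_f$ generated by $f$ and the elements $f^D$. If $f$ is weighted homogeneous with algebraic coefficients, then $\varepsilon=0$.

\begin{theorem}\label{milnorjung}
For every isolated hypersurface singularity, we have $\rho(f)\leq s$ and
\[
\mu=2\dim_\CC\frac{R}{\ca(R)}+s-2\rho(f)+2\varepsilon .
\]
\end{theorem}

\begin{proof}
The two bounds in Theorem \ref{maintheorem} differ by a space of dimension at most $s$, which gives the inequality. By (V1), the algebra $Q_f/V^{n/2}Q_f$ has dimension $(\mu-s)/2$. So $V_R^{n/2}+\Jabs_R$ has colength $(\mu-s)/2-\varepsilon$ in $R$. Adding $\rho(f)$ gives the colength of $\ca(R)$.
\end{proof}

\begin{corollary}\label{buchweitz}
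If $f$ is weighted homogeneous with algebraic coefficients and $n/2$ is not a spectral number, then
\[
\dim_\CC \frac{R}{J_R}=2\dim_\CC\frac{R}{\ca(R)} .
\]
\end{corollary}

\begin{proof}
In this case $R/J_R=Q_f$ and $s=\rho(f)=\varepsilon=0$.
\end{proof}

\begin{remark}
For a plane curve with $r$ branches, one has $s=\rho(f)=r-1$ and $\varepsilon=0$. Theorem \ref{milnorjung} then reads $\mu=2\dim_\CC R/\ca(R)-r+1$, which is the Milnor--Jung formula as interpreted in \cite{E}. Its left side is $\dim_\CC Q_f$, and this equals $\dim_\CC R/J_R$ only when $f$ vanishes in $Q_f$. Example \ref{cones} shows that, from dimension two on, the hypothesis on the coefficients in Corollary \ref{buchweitz} cannot be dropped.
\end{remark}

\subsection{Cones over Projective Hypersurfaces.}
We close by identifying $\rho(f)$ for cones. The following proposition is a consequence of the work of Moore, Piepmeyer, Spiroff and Walker \cite{MPSW} and of Buchweitz and van Straten \cite{BvS}. See \cite{BW2} for a related comparison of Hodge structures.

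\begin{proposition}\label{cycles}
Let $n=2q+2\geq4$, and let $f$ be a form of degree $e$ defining a smooth hypersurface $Z\subset\mathbb P^{n-1}$. Then $\rho(f)$ is the dimension of the space of primitive algebraic classes in $H^{2q}(Z,\QQ)$.
\end{proposition}

\begin{proof}
For graded modules, Hochster's pairing $\theta(M,N)$ is $-e$ times the intersection number of the primitive parts of the classes $\ch_q$ of the associated sheaves on $Z$ \cite{MPSW}. These primitive parts span the primitive algebraic classes, and the intersection form is definite on that space by the Hodge--Riemann relations. So $\theta$ has the stated rank on graded modules.

In general, $\theta(M,N)$ depends only on the topological Chern characters of $M$ and $N$ on the link $L$ of the singularity \cite[Main Theorem]{BvS}. By \cite{Elk}, a module $M\in\MCM(R)$ comes from a coherent sheaf on an \'etale neighbourhood of the vertex of the cone. Pull this sheaf back to the blow-up of the vertex, which is smooth, and restrict its $K$-theory class to the exceptional divisor $Z$. This gives a class $\gamma\in K_0(Z)$. The inclusion of $L$ in the blow-up is homotopic to the projection $L\to Z$ followed by the inclusion of $Z$. So the Chern character of $M$ on $L$ is the pullback of that of $\gamma$, and this is the Chern character of a difference of two graded modules. Thus ungraded modules do not increase the rank.
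\end{proof}

\begin{corollary}
In the situation of Proposition \ref{cycles}, the Hodge conjecture holds for $Z$ if and only if
\[
\dim_\CC\frac{\Jabs_R+\mm^{(q+1)(e-2)}}{\ca(R)}=\dim_\QQ\big(H^{2q}_{\mathrm{prim}}(Z,\QQ)\cap H^{q,q}(Z)\big).
\]
\end{corollary}

\begin{proof}
By (V2), Theorem \ref{maintheorem} and Proposition \ref{cycles}, the left side is the dimension of the space of primitive algebraic classes. These are Hodge classes, and the rest of the rational cohomology of $Z$ is spanned by powers of the hyperplane class.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aus} M. Auslander, \textit{Functors and morphisms determined by objects}, in: Representation theory of algebras (Philadelphia, 1976), Dekker, 1978, 1--244.

\bibitem{BW} M. K. Brown and M. E. Walker, \textit{Standard conjecture D for matrix factorizations}, Adv. Math. 366 (2020), 107092.

\bibitem{BW2} M. K. Brown and M. E. Walker, \textit{The Hodge structure on the singularity category of a complex hypersurface}, Ann. K-Theory 10 (2025), 237--277.

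\bibitem{B} R.-O. Buchweitz, \textit{Maximal Cohen--Macaulay modules and Tate cohomology}, Math. Surveys Monogr. 262, Amer. Math. Soc., 2021.

\bibitem{BF} R.-O. Buchweitz and H. Flenner, \textit{A semiregularity map for modules and applications to deformations}, Compositio Math. 137 (2003), 135--210.

\bibitem{BvS} R.-O. Buchweitz and D. van Straten, \textit{An index theorem for modules on a hypersurface singularity}, Mosc. Math. J. 12 (2012), 237--259.

\bibitem{CHSW} G. Corti\~nas, C. Haesemeyer, M. Schlichting and C. Weibel, \textit{Cyclic homology, cdh-cohomology and negative $K$-theory}, Ann. of Math. 167 (2008), 549--573.

\bibitem{CHWW} G. Corti\~nas, C. Haesemeyer, M. E. Walker and C. Weibel, \textit{Bass' $NK$ groups and cdh-fibrant Hochschild homology}, Invent. Math. 181 (2010), 421--448.

\bibitem{DM} T. Dyckerhoff and D. Murfet, \textit{The Kapustin--Li formula revisited}, Adv. Math. 231 (2012), 1858--1885.

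\bibitem{Eis} D. Eisenbud, \textit{Homological algebra on a complete intersection, with an application to group representations}, Trans. Amer. Math. Soc. 260 (1980), 35--64.

\bibitem{Elk} R. Elkik, \textit{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ecole Norm. Sup. 6 (1973), 553--603.

\bibitem{E} \"O. Esentepe, \textit{The cohomology annihilator of a curve singularity}, J. Algebra 541 (2020), 359--379; arXiv:1807.05471.

\bibitem{E2} \"O. Esentepe, \textit{When is the canonical conductor minimal?}, arXiv:2509.22966.

\bibitem{ET} \"O. Esentepe and R. Takahashi, \textit{Annihilators and decompositions of singularity categories}, arXiv:2306.13223.

\bibitem{G} D. R. Grayson, \textit{The $K$-theory of endomorphisms}, J. Algebra 48 (1977), 439--446.

\bibitem{IT} S. B. Iyengar and R. Takahashi, \textit{Annihilation of cohomology and strong generation of module categories}, Int. Math. Res. Not. (2016), 499--535.

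\bibitem{JKSY} S.-J. Jung, I.-K. Kim, M. Saito and Y. Yoon, \textit{Hodge ideals and spectrum of isolated hypersurface singularities}, Ann. Inst. Fourier 72 (2022), 465--510; numbering as in arXiv:1904.02453.

\bibitem{Kel} B. Keller, \textit{On the cyclic homology of ringed spaces and schemes}, Doc. Math. 3 (1998), 231--259.

\bibitem{KMV} B. Keller, D. Murfet and M. Van den Bergh, \textit{On two examples by Iyama and Yoshino}, Compos. Math. 147 (2011), 591--612.

\bibitem{Kim} K. Kimura, \textit{Stability of annihilators of cohomology and closed subsets defined by Jacobian ideals}, arXiv:2409.17934.

\bibitem{Kn} H. Kn\"orrer, \textit{Cohen--Macaulay modules on hypersurface singularities I}, Invent. Math. 88 (1987), 153--164.

\bibitem{Liu} J. Liu, \textit{Annihilators and dimensions of the singularity category}, arXiv:2202.09584.

\bibitem{MSS} L. Maxim, M. Saito and J. Sch\"urmann, \textit{Thom--Sebastiani theorems for filtered $\mathcal D$-modules and for multiplier ideals}, Int. Math. Res. Not. (2020), 91--111.

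\bibitem{MPSW} W. F. Moore, G. Piepmeyer, S. Spiroff and M. E. Walker, \textit{Hochster's theta invariant and the Hodge--Riemann bilinear relations}, Adv. Math. 226 (2011), 1692--1714.

\bibitem{Mu} D. Murfet, \textit{Residues and duality for singularity categories of isolated Gorenstein singularities}, Compos. Math. 149 (2013), 2071--2100.

\bibitem{MOPW} M. Musta\c{t}\u{a}, S. Olano, M. Popa and J. Witaszek, \textit{The Du Bois complex of a hypersurface and the minimal exponent}, Duke Math. J. 172 (2023), 1411--1436; numbering as in arXiv:2105.01245.

\bibitem{MP} M. Musta\c{t}\u{a} and M. Popa, \textit{Hodge ideals}, Mem. Amer. Math. Soc. 262 (2019), no. 1268.

\bibitem{MP2} M. Musta\c{t}\u{a} and M. Popa, \textit{Hodge ideals for $\QQ$-divisors, $V$-filtration, and minimal exponent}, Forum Math. Sigma 8 (2020), e19.

\bibitem{PS} C. Peters and J. Steenbrink, \textit{Mixed Hodge structures}, Springer, 2008.

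\bibitem{PV} A. Polishchuk and A. Vaintrob, \textit{Chern characters and Hirzebruch--Riemann--Roch formula for matrix factorizations}, Duke Math. J. 161 (2012), 1863--1926.

\bibitem{Q} D. Quillen, \textit{Higher algebraic $K$-theory I}, Lecture Notes in Math. 341, Springer, 1973, 85--147.

\bibitem{Sa} M. Saito, \textit{Hodge ideals and microlocal $V$-filtration}, arXiv:1612.08667.

\bibitem{SS} J. Scherk and J. Steenbrink, \textit{On the mixed Hodge structure on the cohomology of the Milnor fibre}, Math. Ann. 271 (1985), 641--665.

\bibitem{Wang} H.-J. Wang, \textit{On the Fitting ideals in free resolutions}, Michigan Math. J. 41 (1994), 587--608.

\bibitem{Wei} C. Weibel, \textit{The Hodge filtration and cyclic homology}, $K$-Theory 12 (1997), 145--164.

\end{thebibliography}

\end{document}
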